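\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\HoTT}{\mathrm{HoTT}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Sound}{\mathrm{Sound}}
\newcommand{\Prf}{\mathrm{Prf}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Path}{\mathrm{Path}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\refl}{\mathrm{refl}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\V}{\mathrm{V}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
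\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator*{\colim}{colim}

\title[Unprovability in Homotopy Type Theory]{Unprovability of a Theorem of Homotopy Theory\\ in Homotopy Type Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a statement of homotopy theory which holds in every Grothendieck $\infty$-topos but is not provable in homotopy type theory. It says that $n$ commuting endomaps of a type, whose composites have contractible types of self-homotopies, induce an action of $\ZZ^n$ on the type obtained by inverting them. For each numeral $n$ this is provable with one universe. The statement for all $n$ is not provable with a hierarchy of univalent universes closed under pushouts, even if we add propositional resizing, Whitehead's principle and all true sentences of arithmetic. It follows that Voevodsky's two-level system HTS is not conservative over homotopy type theory, and neither is any other extension which proves the syntax sound for its standard interpretation. The countermodel is obtained by gluing along an ultraproduct of functors, each of which is coherent only up to a finite dimension.
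\end{abstract}

\maketitle

\section{Introduction}

Castellan, Clairambault and Dybjer \cite{CCD} proved that extensional Martin-L\"of type theory is a free category with families (cwf), and that its category of contexts is a bifree locally cartesian closed category. Part of such a theorem is the construction of an interpretation of the syntax in an arbitrary model.

In extensional type theory this construction can be carried out internally. A universe gives rise to a cwf, the \emph{standard model}, and so the theory with a hierarchy of universes proves that its fragment with one universe is sound. Suppose that a proposition $P(\bar n)$ is provable in this fragment for every numeral $\bar n$. This is a fact of arithmetic, and from that fact the theory derives $\Pi n.\,P(n)$. Apart from arithmetic, nothing is lost when an argument in the metatheory has to be replaced by one inside the theory.

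For homotopy type theory \cite{HoTT} this reasoning is not available. The equations of the standard model would have to be stated with identity types, and their proofs are subject to coherence conditions. The difficulty was met by Dybjer \cite{Dybjer} when he introduced cwfs. Shulman \cite{Sh14} posed it as a problem for homotopy type theory and related it to the definition of semi-simplicial types. To handle infinite towers of coherence conditions, Voevodsky \cite{HTS} proposed the system HTS, which has a second, strict equality.

These problems are usually regarded as problems about what can be \emph{expressed}. Here we ask whether \emph{theorems} are lost. Is there a statement of homotopy theory which homotopy type theory can express, but cannot prove because its proof needs coherence in all dimensions? We are not asking about logical strength. The consistency statement of the theory holds in all Grothendieck $\infty$-toposes and is unprovable, but this has nothing to do with homotopy.

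We show that the answer is yes. Our example is the following \emph{localisation theorem}.
\begin{itemize}
\item Let $f_1,\dots,f_n$ be commuting endomaps of a type $X$. Assume that every composite of them has a contractible type of self-homotopies, so that they commute in only one way.
\item Then the group $\ZZ^n$ acts on the type $X[f^{-1}]$ obtained by inverting them, with the $i$-th generator acting by $f_i$.
\end{itemize}
An action of $\ZZ^n$ is a family of types over the $n$-torus, so no coherence conditions are needed to state this. Each instance is provable with one universe. We show that the universal statement is not provable, even from all true sentences of arithmetic. Hence the standard interpretation of the syntax cannot be added to homotopy type theory conservatively, and HTS proves statements of homotopy type theory which homotopy type theory does not prove.

The idea is as follows. The action of the monoid $\NN^n$ on $X$ is coherent for a trivial reason, and every functor of $\infty$-categories carries it to a coherent action. A map which is defined only on the $(n-1)$-skeleton of an $\infty$-category need not do so. We construct such a map on the $\infty$-category of spaces which preserves finite limits and destroys the coherence of one particular action. The ultraproduct of these maps over all $n$ is defined in every dimension. It is a left exact functor, and gluing along it gives the countermodel.

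\medskip

\noindent{\bf Related work.} Annenkov, Capriotti, Kraus and Sattler \cite{ACKS} prove that basic two-level type theory is conservative over homotopy type theory. Their argument does not cover the stronger versions, such as HTS, in which the natural numbers of the two levels agree. For work on the internal interpretation of the syntax see Kraus \cite{Kraus} and Altenkirch \cite{Alt}.

Our construction has a precedent in algebra. Rizzardo and Van den Bergh \cite{RVdB} obtain a triangulated category without an enhancement by gluing along a functor which is only finitely coherent. Barthel, Schlank and Stapleton \cite{BSS} use ultraproducts of $\infty$-categories to turn asymptotic statements into exact ones. Rasekh \cite{Rasekh} obtains elementary $\infty$-toposes with nonstandard natural numbers as filter quotients. Filter quotients of Grothendieck $\infty$-toposes inherit the localisation theorem, so they cannot serve as countermodels. The obstruction theory for homotopy actions is due to Cooke \cite{Cooke}, and the gluing of univalent universes to Shulman \cite{Sh15}.

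We turn an $\infty$-category into a cwf by means of the Yoneda embedding. This method was suggested by Shulman \cite{Sh19} and used by Nguyen and Uemura \cite{NU} and by Cherradi \cite{Cherradi}. Two recent preprints \cite{IL,Maruyama} treat the full correspondence between homotopy type theory and elementary $\infty$-toposes. We need only one direction, and we include a proof for our choice of rules.

\medskip

\noindent{\bf Plan.} In Section \ref{sec:results} we state the localisation theorem, prove its instances, and derive the consequences of its unprovability. In Section \ref{sec:models} we show that elementary $\infty$-toposes are closed under ultraproducts and gluing, and that they give rise to cwfs. In Section \ref{sec:counter} we construct the countermodel. A lemma on computation rules is proved in Appendix \ref{app:strict}.

\section{Unprovability in homotopy type theory}\label{sec:results}

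By $\HoTT$ we mean intensional Martin-L\"of type theory with function extensionality and a cumulative hierarchy of univalent universes $\U_0,\U_1,\dots$, closed under $\Pi$, $\Sigma$, identity types, $0$, $1$, $+$, $\N$, W-types, pushouts and propositional truncation. As in \cite{HoTT}, computation rules are judgmental for point constructors and propositional for path constructors. Following \cite{CCD}, we identify the theory with the initial cwf which has this structure. We write $\HoTT_1$ for the fragment with types of levels $0$ and $1$, whose only universe is $\U_0$. Our metatheory is ZFC with a proper class of inaccessible cardinals.

Let $n:\N$, $X:\U_0$ and $f:\Fin(n)\to X\to X$. For $a:\Fin(n)\to\N$ we write $f^a=f_1^{a_1}\circ\dots\circ f_n^{a_n}$, and we let $g=f_1\circ\dots\circ f_n$. We say that $f$ is a \emph{rigid commuting family} if
\[
\Pi i\,j.\ f_i\circ f_j=f_j\circ f_i
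\qquad\text{and}\qquad
\Pi a.\ \mathrm{isContr}(f^a=f^a).
\]
For example, the generators of a monoid embedding $\N^n\hookrightarrow(X\to X)$ form such a family. The \emph{localisation} $X[f^{-1}]$ is the sequential colimit of
\[
X\xrightarrow{\ g\ }X\xrightarrow{\ g\ }X\xrightarrow{\ g\ }\cdots,
\]
that is, the coequaliser of $\id$ and $\mathrm{succ}\times g$ on $\N\times X$. Its inclusions are written $\iota_t:X\to X[f^{-1}]$. The torus $\TT^n$ is the type $\Fin(n)\to S^1$, with base point $*$ and coordinate loops $\mathrm{loop}_i$.

\begin{defi}
$\Loc(n)$ is the proposition that for every $X:\U_0$ and every rigid commuting family $f:\Fin(n)\to X\to X$ there merely exist
\begin{eqnarray*}
E&:&\TT^n\to\U_0,\\
e&:&X[f^{-1}]\simeq E(*),\\
h&:&\Pi i\,t\,x.\ \mathrm{transport}^E(\mathrm{loop}_i,\,e(\iota_t\,x))=e(\iota_t(f_i\,x)).
\end{eqnarray*}
The \emph{localisation theorem} is the closed proposition $\Loc=\Pi n:\N.\,\Loc(n)$.
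\end{defi}

\begin{thm}\label{thm:instances}
For every numeral $\bar n$, the proposition $\Loc(\bar n)$ is provable in $\HoTT_1$. Hence $\Loc$ holds in every Grothendieck $\infty$-topos.
\end{thm}

\begin{proof}
Let $\cC$ be the $\infty$-category of types of $\HoTT_1$ in the context of the hypotheses of $\Loc(\bar n)$. It has finite limits and is locally cartesian closed \cite{Kapulkin}. We have $\Map(A,B)\simeq\Map(1,A\to B)$, and $\Map(1,-)$ takes identity types to path spaces. It follows that pushout types are pushouts in $\cC$, and that $\Map(1,S^1\to A)$ is the free loop space of $\Map(1,A)$. By univalence, $\Map(1,\U_0)$ is the space of objects of $\cC$ of level $0$ \cite{GK}.

By rigidity, the components of the $f^a$ in $\Map(X,X)$ are contractible. They therefore form a discrete submonoid, and $a\mapsto f^a$ defines a functor $B\NN^n\to\cC$. Since $\NN^n$ is commutative, $g$ is an endomorphism of this functor. We form the coequaliser of $\id$ and $\mathrm{succ}\times g$ in $\Fun(B\NN^n,\cC)$. This gives an action of $\NN^n$ on $X[f^{-1}]$ for which $\iota:\N\times X\to X[f^{-1}]$ is equivariant.

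The element $(1,\dots,1)$ acts by the map induced by $g$ and an identification $g\circ g=g\circ g$. By rigidity this identification is reflexivity, so the map is inverse to the shift $\iota_t\,x\mapsto\iota_{t+1}\,x$. Hence all generators act by equivalences, and the action factors through the groupoid completion $(S^1)^n$ of $B\NN^n$. We get a map $(S^1)^n\to\Map(1,\U_0)$, that is, a term $E:\TT^{\bar n}\to\U_0$, together with $e$ and $h$.

In a Grothendieck $\infty$-topos $\N$ is the coproduct of its numerals, so $\Loc$ is the product of its instances.
\end{proof}

We read sentences of first-order arithmetic as propositions, using truncation for $\exists$ and $\vee$. We take Whitehead's principle in the following form: a merely inhabited type $A$ is contractible if $\Omega^m(A,a)$ is connected for all $m:\N$ and $a:A$. Our main result is proved in Sections \ref{sec:models} and \ref{sec:counter}:

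\begin{thm}\label{thm:main}
$\Loc$ is not provable in $\HoTT$ extended with propositional resizing, Whitehead's principle and all true sentences of first-order arithmetic.
\end{thm}

Let $\Prf(d,n)$ be a primitive recursive predicate which says that $d$ codes a derivation in $\HoTT_1$ of an element of $\Loc(\bar n)$. The following closed proposition of $\HoTT$ is a special case of the soundness of $\HoTT_1$:
\[
\Sound\;=\;\Pi d\,n:\N.\ \Prf(d,n)\to\Loc(n).
\]

\begin{thm}\label{thm:sound}
$\Sound$ is not provable in $\HoTT$. Thus no extension of $\HoTT$ which proves the soundness of $\HoTT_1$ for its standard interpretation, with derivations coded in $\N$, is conservative.
\end{thm}

\begin{proof}
By Theorem \ref{thm:instances}, the arithmetical sentence $\forall n\,\exists d.\,\Prf(d,n)$ is true. Together with $\Sound$ it implies $\Loc$. Now apply Theorem \ref{thm:main}.
\end{proof}

Two-level type theory \cite{ACKS} has an inner level, which we take to be $\HoTT$, and an outer level whose equality, called \emph{strict}, satisfies uniqueness of identity proofs and function extensionality. Each level has its own type of natural numbers. In HTS, which we also take over $\HoTT$, these two types coincide.

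\begin{thm}\label{thm:hts}
Two-level type theory, with the axiom that the map from the outer to the inner natural numbers is an isomorphism, is not conservative over $\HoTT$. Neither is HTS.
\end{thm}

\begin{proof}
At the outer level we form the standard model of $\HoTT_1$. Its contexts are outer types, its types of level $i\le1$ over $\Delta$ are functions $\Delta\to\U_i$, and its terms are sections. All equations of a cwf and of its type formers hold up to strict equality. We can therefore define the usual partial interpretation by recursion on raw syntax, and prove by induction on derivations that it is defined on well-formed expressions \cite{Streicher}, \cite[Section 3.3]{CCD}. Here syntax and derivations are coded by outer natural numbers. The fixed family $\Loc(-)$ is interpreted as itself, and by induction the numeral $\bar n$ is interpreted as the image of $n$ in $\N$. This proves $\Sound$ with $d$ and $n$ ranging over the outer natural numbers. When these agree with the inner ones we obtain $\Sound$ itself, and Theorem \ref{thm:sound} applies.
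\end{proof}

\section{Elementary $\infty$-toposes and categories with families}\label{sec:models}

Our countermodel cannot be a Grothendieck $\infty$-topos. In this section we describe a larger class of $\infty$-categories and show that its members model $\HoTT$. By an $\infty$-category we mean a quasi-category \cite{HTT}.

\subsection{Elementary $\infty$-toposes}

The term has several meanings in the literature. We use the following one.

\begin{defi}[Elementary $\infty$-topos]\label{def:elem}
An elementary $\infty$-topos is a locally cartesian closed $\infty$-category $\cX$ with finite limits and colimits, together with maps $u_i:\tilde U_i\to U_i$ for $i\in\NN$. A map is \emph{$i$-small} if it is a pullback of $u_i$. We require the following.
\begin{itemize}
\item (\emph{Univalence}) $\Map(\Delta,U_i)$ is the space of $i$-small maps with codomain $\Delta$.
\item (\emph{Closure}) The $i$-small maps are closed under composition, diagonals, dependent products along $i$-small maps, and finite colimits in slices. Monomorphisms are $0$-small. The maps $u_i$ and $U_i\to1$ are $(i+1)$-small.
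\item (\emph{Inductive types}) The functor $1+(-)$ has a $0$-small initial algebra $\N$. For $i$-small maps $B\to A\to\Delta$, the associated polynomial endofunctor of $\cX/\Delta$ has an $i$-small initial algebra. These algebras remain initial after pullback.
\end{itemize}
\end{defi}

A map is \emph{surjective} if it factors through no proper subobject of its codomain.

Fix inaccessible cardinals $\kappa_0<\kappa_1<\dots<\kappa_\omega$, and let $\cS$ be the $\infty$-category of $\kappa_\omega$-small spaces. For a countable $\infty$-category $C$, the $\infty$-category $\Fun(C,\cS)$ is an elementary $\infty$-topos in which the $i$-small maps are those with $\kappa_i$-small fibres \cite[Section 6.1.6]{HTT}. Initial algebras are constructed by transfinite iteration, which commutes with pullback and stops before $\kappa_i$ over each representable. The same construction gives \emph{indexed W-types}: initial algebras, again $i$-small and stable under pullback, for polynomial endofunctors of the slice over $I$, where $I\to\Delta$ and the maps of the polynomial are $i$-small.

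\subsection{Ultraproducts}\label{sec:ultra}

Fix a nonprincipal ultrafilter on $\{n\in\NN\mid n\ge4\}$. The phrase \emph{almost all} refers to it. The ultraproduct $\prod^*K_n$ of a sequence of simplicial sets is formed in each dimension separately.

A map from a finite simplicial set to $\prod^*K_n$ is a sequence of maps to the $K_n$, up to agreement for almost all $n$. So the ultraproduct inherits lifting properties against inclusions of finite simplicial sets. It also commutes with finite limits, and with exponentiation by and slicing over finite simplicial sets. Consequently it preserves Kan complexes, $\infty$-categories, equivalences, mapping spaces, adjunctions, initial and terminal objects, and $\infty$-categories of algebras of endofunctors; see also \cite[Section 3]{BSS}.

It follows that an ultraproduct of elementary $\infty$-toposes is an elementary $\infty$-topos, with all structure computed factorwise. It has indexed W-types if the factors do.

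\subsection{Gluing}

Let $\Gamma:\cY\to\cZ$ be a functor. The \emph{gluing} $\cZ\downarrow\Gamma$ is the $\infty$-category of triples
\[
X=(X_o\in\cY,\ X_c\in\cZ,\ X_c\to\Gamma X_o).
\]
We call $X_o$ and $X_c$ the \emph{open} and \emph{closed parts} of $X$. The functor $(-)_o$ has a fully faithful right adjoint $jY=(Y,\Gamma Y,\id)$.

\begin{lem}\label{lem:gluing}
Let $\cY$ and $\cZ$ be elementary $\infty$-toposes, where $\cZ$ has indexed W-types. Assume that $\Gamma$ preserves finite limits and $i$-small maps for all $i$. Then $\cZ\downarrow\Gamma$ is an elementary $\infty$-topos. Both parts preserve finite limits, finite colimits and $\N$, and a map is surjective iff both its parts are. The functors $(-)_o$ and $j$ preserve dependent products.
\end{lem}

\begin{proof}
We declare a map $i$-small if both its parts are. Finite colimits are computed in each part, and so are finite limits, since $\Gamma$ preserves them. In particular a subobject of $X$ is a pair of subobjects $Y\subseteq X_o$ and $Z\subseteq X_c\times_{\Gamma X_o}\Gamma Y$. This gives the claim about surjections.

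An object over $\Delta$ amounts to an object $X_o$ over $\Delta_o$ and an object $X_c$ over $\Delta_c\times_{\Gamma\Delta_o}\Gamma X_o$. It is $i$-small iff these two are, because $\Gamma$ preserves $i$-small maps, and these are closed under composition and diagonals.

\medskip\noindent\textbf{Dependent products.} Given $X\to B\to A$, the open part of $\Pi_BX$ is $\Pi_{B_o}X_o$. The closed part is the family which assigns to $(a,k)\in A_c\times_{\Gamma A_o}\Gamma(\Pi_{B_o}X_o)$ the object
\begin{equation}\label{eq:pi}
\Pi_{b\in B_c(a)}\ X_c\bigl(b,\ \Gamma(\mathrm{ev})(k,b)\bigr).
\end{equation}
Indeed, a map into this object from $Q$ over $A$ consists of a map $Q_o\times_{A_o}B_o\to X_o$ over $B_o$ and a compatible map $Q_c\times_{A_c}B_c\to X_c$ over $B_c$. The formula shows that small maps are closed under dependent products, and that $(-)_o$ and $j$ preserve them.

\medskip\noindent\textbf{Universes.} Let $U_i$ have open part $U_i^{\cY}$ and closed part
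\[
\Sigma_{a\in\Gamma U_i^{\cY}}\ \bigl((\Gamma\tilde U_i^{\cY})(a)\to U_i^{\cZ}\bigr).
\]
A map $\Delta\to U_i$ is an $i$-small $X_o$ over $\Delta_o$ together with an $i$-small object over $\Delta_c\times_{\Gamma\Delta_o}\Gamma X_o$, as required. Both parts of $U_i$ are $(i+1)$-small.

\medskip\noindent\textbf{Inductive types.} The object $\Gamma\N$ has a point and an endomap, so there is a unique algebra map $\N\to\Gamma\N$. The resulting triple is the initial algebra of $1+(-)$.

For a polynomial over $\Delta$, let $W_o$ be the initial algebra of its open part. By \eqref{eq:pi}, the polynomial acts on objects with open part $W_o$ as an indexed polynomial endofunctor of the slice of $\cZ$ over $\Delta_c\times_{\Gamma\Delta_o}\Gamma W_o$. Let $W_c$ be its initial algebra. For any algebra $X$ there is a unique algebra map $W_o\to X_o$. The algebra maps $W\to X$ above it are the algebra maps from $W_c$ to the pullback of $X_c$ along $\Gamma W_o\to\Gamma X_o$, and these form a contractible space. Both constructions are small and stable under pullback.
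\end{proof}

\subsection{The cwf of representable types}

\begin{prop}\label{prop:cwf}
Let $\cX$ be a small elementary $\infty$-topos. There is a cwf which models $\HoTT$ with propositional resizing, in which contexts present objects of $\cX$, types of level $i$ present the $i$-small maps, terms present their sections, and each type former presents the corresponding operation of $\cX$.
\end{prop}

Let $\cW$ be the injective model category of simplicial presheaves on a simplicial category which presents $\cX$. It is a presheaf topos, and its cofibrations are the monomorphisms. We use the following results of Shulman \cite[Sections 5, 6 and 8]{Sh19}.
\begin{itemize}
\item The fibrations of $\cW$ interpret $\Sigma$-types, $\Pi$-types with function extensionality, and identity types. These present composition, dependent products and diagonals in the $\infty$-category of presheaves on $\cX$.
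\item For each sufficiently large inaccessible $\mu$, the $\mu$-small fibrations are closed under these operations. They are the strict pullbacks of a univalent fibration with fibrant base $\V$. A classifying map can be prescribed in advance on any subobject of the base.
\end{itemize}

Let $y$ be the Yoneda embedding of $\cX$. For each map $u$ of $\cX$ choose a fibration between fibrant objects which presents $y(u)$. Choose inaccessibles $\mu_0<\mu_1<\cdots$, with universes $\V_i$, such that all these fibrations are $\mu_0$-small and $\V_i$ is $\mu_{i+1}$-small.

We write $L$ for the partial map classifier of $\cW$ or of one of its slices. Every object $LA$ is injective, and therefore trivially fibrant. Replacing $\V_{i+1}$ by $\V_{i+1}\times L\V_i$, we may assume that the classifying map $\V_i\to\V_{i+1}$ is a monomorphism.

The embedding $y$ does not preserve inductive types, so we cannot use those of $\cW$. We use those of $\cX$ instead, and the following lemma makes their computation rules strict.

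\begin{lem}\label{lem:strict}
Let $\Phi$ be a finite sum of polynomial endofunctors of $\cW/\Delta$ given by $\mu_i$-small fibrations, and let $I$ be a $\Phi$-algebra whose carrier is a $\mu_i$-small fibration. There is a trivial fibration of $\Phi$-algebras $I'\to I$, with $I'$ again $\mu_i$-small and constructed stably under pullback, such that the following holds in every context over $\Delta$.

Let $C\to I'$ be a fibration of $\Phi$-algebras, $s$ a section, and $k$ a homotopy which witnesses that $s$ commutes with the constructors. Then $(s,k)$ is connected by a path to a pair $(s',\refl)$, where $s'$ commutes strictly with the constructors.
\end{lem}

\begin{proof}
See Appendix \ref{app:strict}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cwf}]
We call a fibrant object \emph{representable} if it presents an object in the image of $y$. Recall that $y$ is fully faithful and preserves finite limits and dependent products. In particular $y(u_i)$ is univalent, so its classifying map $yU_i\to\V_i$ is a homotopy monomorphism \cite{GK}.

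Let $\U_i\subseteq\V_i$ consist pointwise of the components in the image of this map. The inclusion is a fibration, because trivial cofibrations are pointwise bijective on components. The universal fibration restricted to $\U_i$ presents $y(u_i)$, and $\U_i\subseteq\U_{i+1}$.

A type of level $i$ over $\Delta$ is a map $\Delta\to\U_i$. Terms are sections, and contexts are iterated extensions of $1$. As in \cite{KL}, it suffices to interpret each rule in its generic context. All other instances are then defined by substitution.

\medskip\noindent\textbf{$\Pi$, $\Sigma$, $1$, identity types and universes.} We use those of $\cW$. The generic contexts are built from the $\U_i$ by $\Sigma$, $\Pi$ and identity types, so they are representable. By the closure conditions of Definition \ref{def:elem}, the classifying maps land in the appropriate $\U_i$. Function extensionality and univalence are inherited from $\cW$. Resizing holds because all monomorphisms of $\cX$ are $0$-small.

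\medskip\noindent\textbf{$0$, $+$, $\N$, W-types and pushouts.} The generic context of the formation rule is representable, so the required object exists in $\cX$. We present it by a $\mu_0$-small fibration $I$, pulled back from one of the chosen ones. Its constructors are presented by maps and homotopies, since all objects of $\cW$ are cofibrant. The point constructors make $I$ an algebra as in Lemma \ref{lem:strict}, and we interpret the type by $I'$. The path constructor of a pushout lifts along the trivial fibration $I'\to I$.

The generic context of the elimination rule is again representable, and so is the family into which we eliminate. The universal property in $\cX$ is stable under pullback. It therefore gives an eliminator $s$, with a homotopy $k$ for the point constructors and, for pushouts, a witness of the computation rule for the path constructor; compare \cite{AGS}. Lemma \ref{lem:strict} connects $(s,k)$ to $(s',\refl)$. We take $s'$ as the eliminator and transport the remaining witness along this path.

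\medskip\noindent\textbf{Truncation.} Propositional truncation is now definable up to a propositional computation rule \cite{Rijke}. We apply Lemma \ref{lem:strict} in the same way. By its universal property it presents the least subobject through which a map factors.

\medskip\noindent\textbf{Cumulativity.} We treat the levels in increasing order. The generic context of a rule at level $i$ is a subobject of that at level $i+1$. Each choice above is a classifying map or a solution of a lifting problem. This includes the choice of $I$ with its constructors and the choice of $s$ with its witnesses: by univalence and the universal property, both are sections of trivial fibrations. Hence each choice can be made to extend the one at the previous level, and the inclusions $\U_i\subseteq\U_{i+1}$ commute with all operations.
\end{proof}

\section{A countermodel}\label{sec:counter}

In Section \ref{sec:rigid} we construct a space with a rigid commuting family of $n$ endomaps. In Section \ref{sec:functor} we construct a left exact map on the $(n-1)$-skeleton of $\cS$. In Section \ref{sec:noaction} we show that the conclusion of the localisation theorem fails for the image of the family under this map. Throughout these three sections $n\ge4$ is fixed. In Section \ref{sec:glued} we take the ultraproduct and glue.

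\subsection{A rigid commuting family}\label{sec:rigid}

Let $H$ be Higman's group. It is infinite, its integral homology is that of a point, and it has a finite classifying space \cite{DV}. Its Euler characteristic is therefore $1$, so its centre is trivial by Gottlieb's theorem \cite{Gottlieb}. We define
\[
\pi=\bigoplus_{v\in\NN^n}H,\qquad
\varphi^a:\pi\to\pi,\quad(\varphi^ax)_v=x_{v+a}\qquad(a\in\NN^n).
\]
The group $\pi$ has trivial centre, and $B\pi$ is acyclic by the K\"unneth theorem. The $\varphi^a$ are surjective and form an action of $\NN^n$.

They also act on the group ring $R=\QQ[\pi]$, where they preserve the unit $\QQ\to R$ and the augmentation $R\to\QQ$. Hence $\NN^n$ acts on the space
\[
P=E\pi\times_\pi K(R,n),
\]
where $\pi$ acts on $R$ by left multiplication. We write $f^a$ for the action of $a$, and $f_1,\dots,f_n$ for the generators. The projection $P\to B\pi$ has an equivariant zero section $b_0$. Let
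\[
b_a=f^a\circ b_0=b_0\circ B\varphi^a.
\]

\begin{lem}\label{lem:rigid}
The component of $f^a$ in $\Map(P,P)$ and the component of $b_a$ in $\Map(B\pi,P)$ are contractible.
\end{lem}

\begin{proof}
Let $R_a$ be $R$ with $\pi$ acting through $\varphi^a$. We first show that $H^*(\pi;R_a)=0$. Choose $r$ summands of $\pi$ with indices $v\ge a$. They form a direct factor $H^{\times r}$ on which $\varphi^a$ is injective, so $R_a$ is a free $\QQ[H^{\times r}]$-module. As $H$ is infinite, $H^0(H;\QQ[H])=0$. As $BH$ is finite, its cohomology commutes with direct sums and satisfies the K\"unneth formula. So $H^q(H^{\times r};R_a)=0$ for $q<r$. The Lyndon--Hochschild--Serre spectral sequence gives $H^q(\pi;R_a)=0$ for $q<r$, and $r$ is arbitrary.

Now let $A$ be $P$ or $B\pi$, and consider the fibration $\Map(A,P)\to\Map(A,B\pi)$. The component of the base determined by $\varphi^a$ is the classifying space of the centraliser of the image of $\varphi^a$, so it is contractible. The $q$-th homotopy group of the fibre is $H^{n-q}(A;R_a)$. For $q\ge1$ this equals $H^{n-q}(\pi;R_a)=0$, because the fibres of $A\to B\pi$ are $(n-1)$-connected.
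\end{proof}

\subsection{A left exact map on a skeleton}\label{sec:functor}

The monoid $\NN^n$ acts on $\Map(B\pi,Y)$ by precomposition, naturally in $Y\in\cS$. Let
\[
\cO\to\cS\times B\NN^n
\]
be the corresponding left fibration. Its objects are pairs $(Y,b)$ with $b:B\pi\to Y$. An arrow $(Y,b)\to(Y',b')$ is a pair $(u,a)$ with $u:Y\to Y'$ and $a\in\NN^n$, together with a homotopy $u\circ b\circ B\varphi^a\simeq b'$.

We call $b$ \emph{essential} if it is nontrivial on fundamental groups. If the target of an arrow is essential, then so is its source.

Let $\Lambda(Y,b)$ be the space of self-homotopies of $b$ which are constant at the base point of $B\pi$. Since the $B\varphi^a$ preserve the base point, this is a functor $\Lambda:\cO\to\cS$, and there is a natural fibre sequence
\begin{equation}\label{eq:fibre}
\Omega^2(Y,b(*))\to\Lambda(Y,b)\to\Omega(\Map(B\pi,Y),b).
\end{equation}

\begin{lem}\label{lem:lambda}
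If $b$ is not essential, then $\Lambda(Y,b)$ is contractible. Moreover, $\Lambda(P,b_a)$ is a $K(R,n-2)$. The arrows $(f^c,0)$ and $(\id,c)$ from $(P,b_a)$ to $(P,b_{a+c})$ act on $R$ by $\varphi^c$ and by the identity, respectively.
\end{lem}

\begin{proof}
The based maps $B\pi\to Y$ which are not essential are the based maps to the universal cover of the base component of $Y$. As $B\pi$ is acyclic, these form a contractible space, by induction on the Postnikov tower. For $(P,b_a)$, the third term of \eqref{eq:fibre} is contractible by Lemma \ref{lem:rigid}. So $\Lambda(P,b_a)$ is naturally equivalent to $\Omega^2P$.
\end{proof}

Let $J\subseteq\cS$ be the $(n-1)$-skeleton of the simplicial set $\cS$. Let $\cO_J$ be the part of $\cO$ over $J\times B\NN^n$, and let $\cO_J^\circ\subseteq\cO_J$ be the full simplicial subset on the essential objects.

We write $B\ZZ^n$ for the nerve of $\ZZ^n$. Choose a nonzero class $\omega\in H^n(B\ZZ^n;\QQ)$. Let
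\[
F\to M\xrightarrow{\ p\ }B\ZZ^n,\qquad F=K(\QQ,n-1),
\]
be the principal Kan fibration which it classifies, with $M$ countable. The fundamental class of $F$ transgresses to $\pm\omega\neq0$, so
\begin{equation}\label{eq:trans}
\text{the restriction }H^{n-1}(M;\QQ)\to H^{n-1}(F;\QQ)\text{ is zero.}
\end{equation}

The next lemma is the reason for working on a skeleton.

\begin{lem}\label{lem:lift}
The projection $\cO_J^\circ\to B\NN^n\to B\ZZ^n$ lifts along $p$ to a map $\lambda:\cO_J^\circ\to M$.
\end{lem}

\begin{proof}
For essential $b$, let $\ell(b)\in\NN^n$ be the lexicographically least index of a summand of $\pi$ on which $b$ is nontrivial. This depends only on the homotopy class of $b$. The map $\varphi^a$ takes the summand with index $v$ isomorphically to the one with index $v-a$ if $v\ge a$, and kills it otherwise. Hence
\begin{equation}\label{eq:label}
\ell(b\circ B\varphi^a)=\ell(b)+a.
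\end{equation}

Let $[b]$ be the class of $b$ for the equivalence relation generated by homotopy and by $b\sim b\circ B\varphi^a$. Being essential is a property of $[b]$, since $\varphi^a$ is surjective. Define a simplicial set $Q$ as follows. A simplex is a simplex $Y_0\to\dots\to Y_m$ of $J$ together with a class $[b]$ of maps $B\pi\to Y_0$ whose image in $Y_m$ is essential. Such a simplex is degenerate if the simplex of $J$ is. So $Q$ has dimension at most $n-1$. There is an evident map $\cO_J^\circ\to Q$.

To an edge $(u,[b])$ of $Q$ we assign
\[
\delta(u,[b])=\ell(b)-\ell(u\circ b)\in\ZZ^n.
\]
By \eqref{eq:label} this does not depend on the representative $b$. It is a cocycle, and so defines a map $Q\to B\ZZ^n$. For an edge $(u,a):(Y,b)\to(Y',b')$ of $\cO_J^\circ$, equation \eqref{eq:label} gives
\[
a-\delta(u,[b])=\ell(b')-\ell(b).
\]
Thus the cocycles $a$ and $\delta$ on $\cO_J^\circ$ are cohomologous. The projection to $B\ZZ^n$ is therefore homotopic to a map which factors through $Q$. Since $H^n(Q;\QQ)=0$, it pulls $\omega$ back to zero, and the lift exists.
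\end{proof}

We shall use the following remark twice. Let $K^\circ\subseteq K$ be a \emph{sieve}, that is, a simplicial subset which contains every simplex whose last vertex it contains. Then a map $K^\circ\to\cS$ has an extension to $K$ with contractible values at all other vertices, and this extension is unique up to equivalence. Indeed, maps and natural transformations can be extended one simplex at a time, since the last vertex of each new simplex goes to a terminal object.

Fix $\lambda$ as in Lemma \ref{lem:lift}, and let $C=B\NN^n\times M$. Since $M$ is a Kan complex, the formula
\begin{equation}\label{eq:twist}
\bigl((Y,b),\beta\bigr)\ \longmapsto\ \Map\bigl(\Path_M(\beta,\lambda(Y,b)),\ \Lambda(Y,b)\bigr)
\end{equation}
defines a map $\cO_J^\circ\times M\to\cS$. We extend it to $\cO_J\times M$ by contractible spaces. It classifies a left fibration over $\cO_J\times M$, which we compose with the left fibration $\cO_J\times M\to J\times C$.

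\begin{defi}
We let $\Gamma_n:J\to\Fun(C,\cS)$ be the map which classifies this composite.
\end{defi}

Thus $\Gamma_n(Y)(\beta)$ is a space over $\Map(B\pi,Y)$. Its fibre is \eqref{eq:twist} over an essential $b$, and is contractible over any other $b$.

\begin{lem}\label{lem:lex}
$\Gamma_n$ preserves terminal objects, pullback squares and $i$-small maps. It takes a set to the constant diagram on that set, naturally in the set.
\end{lem}

\begin{proof}
If $Y$ is a set, then $\Map(B\pi,Y)\simeq Y$ and no map is essential. This proves the last claim and the claim about terminal objects.

A pullback square of spaces has dimension $2$, so it lies in $J$. The functor $\Map(B\pi,-)$ preserves it. We must show that for each $b$ at the initial vertex, and each $\beta$, the square of fibres is a pullback. The point $b$ determines a lift of the square to $\cO_J$, and $\Lambda$ takes this lift to a pullback. Its essential vertices span a sieve in the square, which is empty or has an initial vertex. So $\lambda$ is homotopic on this sieve to a constant $\beta'$.

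The square of fibres therefore agrees on the sieve with $\Map(\Path_M(\beta,\beta'),\Lambda(-))$. Both squares have contractible values at the other vertices, by Lemma \ref{lem:lambda}. Hence they are equivalent, and the second is a pullback.

Finally, $B\pi$ and the path spaces of $M$ are countable. So if $Y\to Y'$ has $\kappa_i$-small fibres, the same holds for the induced maps on $\Map(B\pi,-)$, on $\Lambda$, and on the spaces \eqref{eq:twist}.
\end{proof}

\subsection{Non-existence of an action}\label{sec:noaction}

Write $\mathbf 1=(1,\dots,1)$ and $g=f^{\mathbf 1}$. Let $T\in\Fun(C,\cS)$ be the sequential colimit of $\Gamma_n(P)$ along $\Gamma_n(g)$, with inclusions $\iota_t$.

\begin{prop}\label{prop:noaction}
There is no functor $B\ZZ^n\to\Fun(C,\cS)$ with value $T$ whose generators $\tau_i$ satisfy $\tau_i\circ\iota_t\simeq\iota_t\circ\Gamma_n(f_i)$ for all $i$ and $t$.
\end{prop}

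\begin{proof}
Assume that there is one. We construct a cohomology class which contradicts \eqref{eq:trans}.

\medskip\noindent\textbf{Components.} The point $\lambda_a=\lambda(P,b_a)$ lies in the fibre $F$. By Lemmas \ref{lem:rigid} and \ref{lem:lambda}, the part of $\Gamma_n(P)(\beta)$ over the component of $b_a$ is
\[
\Map\bigl(\Path_M(\beta,\lambda_a),\ K(R,n-2)\bigr).
\]
Since $B\ZZ^n$ has one vertex, $p$ identifies the set of components of $\Path_M(\beta,\lambda_a)$ with $\ZZ^n$. Each component is a $K(\QQ,n-2)$, and its homotopy group is canonically $\QQ$ because $p$ is principal. Let $G_a(\beta)$ be the space of those maps which induce the unit $\QQ\to R$ on every component. It is a component of $\Gamma_n(P)(\beta)$, and it is a $K(R^{\ZZ^n},n-2)$.

Three kinds of maps act on these components. Their effect on $R^{\ZZ^n}$ follows from Lemma \ref{lem:lambda} and the fact that $\lambda$ lifts the projection to $B\ZZ^n$.
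\begin{enumerate}
\item The map $\Gamma_n(f^c)$ takes $G_a$ to $G_{a+c}$. It applies $\varphi^c$ to the values and fixes the index set $\ZZ^n$.
\item The arrow $c$ of $B\NN^n$ takes $G_a$ to $G_{a+c}$. It fixes the values and translates the index set by $c$.
\item A path from $\beta$ to $\beta'$ over $c\in\ZZ^n$ takes $G_a(\beta)$ to $G_a(\beta')$. It fixes the values and translates the index set by $-c$.
\end{enumerate}

For $a\in\NN^n$ let $T_a(\beta)=\colim_tG_{a+t\mathbf 1}(\beta)$. This is a component of $T(\beta)$. It is a $K(D,n-2)$, where $D$ is the colimit of $R^{\ZZ^n}$ along $\varphi^{\mathbf 1}$. Evaluation at the index $0$, followed by the augmentation, defines a homomorphism
\[
\varepsilon:D\to\QQ.
\]

\medskip\noindent\textbf{A fibration over $M$.} By (1) and the assumption on the $\tau_i$, the equivalence $\tau^c$ takes $T_0$ to $T_c$ and preserves $\varepsilon$, for every $c\in\NN^n$. By (2), the arrow $c$ of $B\NN^n$ is also an equivalence from $T_0$ to $T_c$.

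Our assumption extends $T$ to a functor on $B\NN^n\times B\ZZ^n\times M$. We restrict it along the homomorphism $c\mapsto(c,-c)$ from $\NN^n$ to $\NN^n\times\ZZ^n$. Then the components $T_0(\beta)$ form a subfunctor on $B\NN^n\times M$ which takes all arrows to equivalences. It therefore factors through the groupoid completion $B\ZZ^n\times M$. Restricting along
\[
(p,\id):M\to B\ZZ^n\times M,
\]
we obtain a fibration $\xi$ over $M$ with fibre $K(D,n-2)$.

The monodromy of $\xi$ along a path over $c\in\NN^n$ is the composite of (3), (2) and $\tau^{-c}$. The two translations cancel, so it preserves $\varepsilon$. Such paths and their inverses generate the fundamental groupoid of $M$. Hence $\varepsilon$ is a map from the local system $D$ of $\xi$ to the constant system $\QQ$.

Recall that a fibration with fibre $K(D,n-2)$ has an obstruction class in degree $n-1$, with local coefficients $D$, which vanishes iff there is a section. It is natural for pullback and for fibrewise maps. Applying $\varepsilon$ to the obstruction class of $\xi$, we get
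\[
\theta\in H^{n-1}(M;\QQ).
\]

\medskip\noindent\textbf{Restriction to $F$.} Since $p$ is constant on $F$, the restriction of $\xi$ to $F$ is the original family $\beta\mapsto T_0(\beta)$. For $\beta\in F$, the component of $\Path_M(\beta,\lambda_0)$ with index $0$ is $\Path_F(\beta,\lambda_0)$. Let $S(\beta)$ be the space of maps $\Path_F(\beta,\lambda_0)\to K(\QQ,n-2)$ which induce the identity of $\QQ$. It is a $K(\QQ,n-2)$. We have fibrewise maps over $F$
\[
T_0\longleftarrow G_0\longrightarrow S.
\]
The first is $\iota_0$, and the second is given by restriction to the index $0$ and the augmentation. On homotopy groups, the second is the first followed by $\varepsilon$. So the restriction of $\theta$ to $F$ is the obstruction class of $S$.

A section of $S$ would be a map
\[
\Sigma_{\beta\in F}\,\Path_F(\beta,\lambda_0)\to K(\QQ,n-2)
\]
which is an equivalence on each fibre. This is impossible, since its domain is contractible. Hence $\theta$ restricts to a nonzero class on $F$, which contradicts \eqref{eq:trans}.
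\end{proof}

\subsection{The glued model}\label{sec:glued}

We now let $n$ vary, and write $J_n$, $C_n$ and $P_n$ for the objects constructed above.

Proposition \ref{prop:noaction} excludes a global action, whereas $\Loc$ asserts only mere existence. To account for this we adjoin an initial object to $C_n$ and let
\[
\cZ_n=\Fun(C_n^{\triangleleft},\cS).
\]
If $Z\to1$ is surjective in $\cZ_n$, then $Z$ is nonempty at the initial object, and so $Z$ has a global element. Let $\Gamma_n^+:J_n\to\cZ_n$ be $\Gamma_n$ followed by right Kan extension, which places the limit of a diagram at the new object. Since $C_n$ is countable and connected, Lemma \ref{lem:lex} also holds for $\Gamma_n^+$.

Every $m$-simplex of $\cS$ lies in $J_n$ for all $n>m$. Hence $\prod^*J_n=\prod^*\cS$, and the ultraproduct of the $\Gamma_n^+$ is a functor of $\infty$-categories
\[
\Gamma:\cY\to\cZ,\qquad\cY=\textstyle\prod^*\cS,\qquad\cZ=\prod^*\cZ_n.
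\]
It preserves finite limits and $i$-small maps. By Section \ref{sec:ultra} and Lemma \ref{lem:gluing}, the gluing $\cX=\cZ\downarrow\Gamma$ is an elementary $\infty$-topos. By Proposition \ref{prop:cwf} it gives a model of $\HoTT$ with propositional resizing. Theorem \ref{thm:main} follows from the next two lemmas.

\begin{lem}\label{lem:axioms}
The model satisfies all true sentences of first-order arithmetic and Whitehead's principle. Its type of natural numbers is $j\N$.
\end{lem}

\begin{proof}
On ultraproducts of sets, $\Gamma$ is the constant diagram functor. By Lemma \ref{lem:gluing}, the restriction of $j$ to these objects preserves finite sums, surjections and $\N$, as well as finite limits and dependent products. It therefore preserves the interpretation of arithmetical formulas. True sentences hold in the ultrapower of the category of sets by \L o\'s's theorem.

Suppose that $A\to\Delta$ satisfies the hypothesis of Whitehead's principle. The iterated loop spaces form a pointed object over $\N\times A$, whose fibre at a successor is the loop object of the previous fibre. The hypothesis says that its base point is surjective, and that $A\to\Delta$ is surjective. All this is preserved by the open and the closed part, and so holds in almost all factors $\cS$ and $\cZ_n$. There it says that the fibres of the map are weakly contractible spaces. Thus both parts of $A\to\Delta$ are equivalences.
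\end{proof}

\begin{lem}
The model does not satisfy $\Loc$.
\end{lem}

\begin{proof}
The sequence $(n)_n$ is a global element of $\N$ in $\cY$, and hence gives a global element $\nu$ of $\N=j\N$ in $\cX$. The type $\Fin(\nu)$ is then also in the image of $j$. Let $X=j(P_n)_n$, which is $0$-small. Let $f:\Fin(\nu)\times X\to X$ be the image under $j$ of the families of Section \ref{sec:rigid}.

\medskip\noindent\textbf{The hypothesis holds.} The type which says that $f$ is a rigid commuting family is built by $\Pi$, products and identity types from objects in the image of $j$. So it lies in the image of $j$, and it has a global element as soon as its open part has one. The open part is computed factorwise, and it is inhabited by Lemma \ref{lem:rigid}.

\medskip\noindent\textbf{The conclusion fails.} Let $A$ be the type of triples $(E,e,h)$ for this family, and suppose that $A\to1$ is surjective. Then $A_c\to1$ is surjective, so $A_c$ has a global element.

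Over $A$ we have the generic triple. It consists of an object over $A\times\TT^\nu$, an equivalence of its fibre over $A\times\{*\}$ with $A\times X[f^{-1}]$, and a homotopy which describes the action of the coordinate loops on this fibre. This is a finite diagram described by finite limits. We take its closed part and pull it back along the global element of $A_c$. We obtain such a triple in $\cZ$, and hence in $\cZ_n$ for almost all $n$.

It remains to identify the objects involved. The closed part preserves products, coequalisers and $\N$. So the $n$-th factor of $X[f^{-1}]_c$ is the sequential colimit of $\Gamma_n^+(P_n)$ along $\Gamma_n^+(g)$. Since $\Gamma_n^+$ preserves products and is constant on sets, the $n$-th factor of $f_c$ is the family of the maps $\Gamma_n^+(f_i)$.

In $\HoTT$ the torus is a pointed connected $1$-type. Its fundamental group is $\Fin(\nu)\to\ZZ$, with the coordinate loops as basis. This group is the image under $j$ of $(\ZZ^n)_n$, and the closed part preserves finite limits and surjections. So for almost all $n$, the $n$-th factor of $(\TT^\nu)_c$ is pointed, connected and $1$-truncated, with constant fundamental group $\ZZ^n$. It is therefore the constant diagram on $B\ZZ^n$.

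An object of $\cZ_n$ over this constant diagram is a functor $B\ZZ^n\to\cZ_n$. After restriction from $C_n^\triangleleft$ to $C_n$, our triple is a functor of the kind excluded by Proposition \ref{prop:noaction}.
\end{proof}

\section{Conclusion}

We have shown that the localisation theorem holds in every Grothendieck $\infty$-topos and that each of its instances is provable with one universe, but that it is not provable in homotopy type theory. Adding true arithmetic does not help. So the coherence problem limits what the theory can prove, even about notions which it can express. In particular, the interpretation of the free cwf in the standard model yields new theorems when it is added to homotopy type theory, and HTS is not a conservative extension.

Our model does not satisfy excluded middle, and $\Loc$ holds in its open part. We have therefore not shown that the negation of $\Loc$ is consistent, and Theorem \ref{thm:main} makes no claim about the theory with classical axioms.

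\appendix

\section{Proof of Lemma \ref{lem:strict}}\label{app:strict}

We reason in the internal extensional language of the topos $\cW/\Delta$, and write $\equiv$ for its equality. An element of $\Phi X$ is a pair $(a,x)$, where $a$ is a constructor label and $x$ is a family of elements of $X$ indexed by the arity of $a$. We write $\sigma:\Phi I\to I$ for the algebra structure, and $\eta:X\to LX$ for the inclusion of the total elements among the partial ones.

\medskip\noindent\textbf{The algebra $I'$.} The endofunctor $X\mapsto I\times L(\Phi X)$ is polynomial. Let
\[
I'\cong I\times L(\Phi I')
\]
be its initial algebra in the ordinary category $\cW/\Delta$. As a W-type in a presheaf topos it is stable under pullback, and it is $\mu_i$-small because $\mu_i$ is inaccessible. The projection $r:I'\to I$ is a trivial fibration, since $L(\Phi I')$ is injective. We define
\[
\sigma'(a,x)\equiv\bigl(\sigma(a,r\circ x),\ \eta(a,x)\bigr).
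\]
Then $r$ is a strict map of $\Phi$-algebras.

\medskip\noindent\textbf{Sections of trivial fibrations.} We show that, in any context, a trivial fibration of $\Phi$-algebras $Q\to I'$ has a strict algebra section. Trivial fibrations lift against monomorphisms. So there is an operation which extends each partial element of a fibre $Q(z)$ to a total one.

We define $q(z)\in Q(z)$ by recursion on $z\equiv(z_0,w)$, where $w$ is a partial element of $\Phi I'$. Consider the condition that $w$ is total, with value $(a,x)$, and that $z\equiv\sigma'(a,x)$. Under this condition $q\circ x$ is already defined, and the algebra structure of $Q$ gives an element $\sigma_Q(a,q\circ x)$ of $Q(z)$. We let $q(z)$ be the extension of this partial element. Then
\[
q(\sigma'(a,x))\equiv\sigma_Q(a,q\circ x).
\]

\medskip\noindent\textbf{Strict computation.} Let $C\to I'$ be a fibration of algebras. We are given a section $s$ and paths
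\[
k(a,x):s(\sigma'(a,x))=\sigma_C(a,s\circ x).
\]
Let $Q(z)=\Sigma_{c\in C(z)}(s(z)=c)$, which is a trivial fibration over $I'$. We make $Q$ an algebra over $I'$ by
\[
\sigma_Q(a,(c,\gamma))\equiv\bigl(\sigma_C(a,c),\ k(a,x)\cdot\mathrm{ap}_{\sigma_C(a,-)}(\mathrm{funext}\,\gamma)\bigr),
\]
where $(c,\gamma)$ is a family over $x$. By the previous step $Q$ has a strict algebra section $(s',\gamma)$. Its first component says that $s'$ commutes strictly with the constructors. Its second component is a homotopy $\gamma$ from $s$ to $s'$ with
\[
\gamma(\sigma'(a,x))\equiv k(a,x)\cdot\mathrm{ap}_{\sigma_C(a,-)}(\mathrm{funext}(\gamma\circ x)).
\]
By function extensionality, these are the data of a path from $(s,k)$ to $(s',\refl)$. \qed

\end{document}
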